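\documentclass[reqno]{amsart}
\usepackage{amssymb,a4wide}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\N}{\mathbb N}
\newcommand{\I}{\mathcal I}
\newcommand{\J}{\mathcal J}
\newcommand{\F}{\mathcal F}
\newcommand{\B}{\mathcal B}
\newcommand{\LL}{\mathcal L}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rank}{\operatorname{rank}}
\DeclareMathOperator*{\Lim}{Lim}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\title[Uniqueness for arbitrary operator ideals]{Pe\l czy\'nski's uniqueness problem for arbitrary operator ideals}
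\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $\I$ and $\J$ be non-zero two-sided ideals of $B(\ell_2)$, with no norm or
topology prescribed. We prove that if the identity of $\J$ factors through
$\I$ by Borel additive maps, then $\J=\I$ or $\J$ is the Hilbert--Schmidt class.
Thus every ideal is determined by its additive Borel group. In particular,
the recent solution of Pe\l czy\'nski's problem by Guo and Huang extends from
separable Banach ideals to all separable quasi-Banach ideals, and from
isomorphisms to complemented embeddings. Measurability cannot be omitted:
we exhibit continuum many distinct non-separable Banach ideals which are
mutually isomorphic. On the other hand, the weak trace class is not
isomorphic to any other quasi-Banach ideal with the Fatou property.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Uniqueness of symmetric structure}
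A symmetric sequence space $E$ gives rise to the ideal $C_E$ of operators on
$H=\ell_2$ whose singular values belong to $E$. In 1979 Pe\l czy\'nski raised
the following problem for separable Banach spaces $E,F$; see
\cite{Arazy,Arazy83}.
\begin{quote}
Can two different ideals $C_E$ and $C_F$ be isomorphic?
\end{quote}
After partial results of Arazy \cite{Arazy}, Guo and Huang \cite{GH} proved
that they cannot. Their proof also shows that a complemented embedding of
$C_F$ into $C_E$ forces $F=E$ or $F=\ell_2$, provided that triangular
truncation is unbounded on $C_F$ or bounded on both ideals.

Less is known without local convexity. Gao, Huang, Sukochev and Yu
\cite[Corollary A.6]{GHSY} obtained uniqueness for quasi-Banach spaces $E,F$
when neither contains $\ell_2$ and one of them does not contain $c_0$. The
argument of \cite{GH} averages operators in the ideal norm and uses diagonal
projections. These tools already fail in the Schatten classes $C_p$, $p<1$;
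see \cite[Section 2]{HSY}.

We show that the norm can be dispensed with altogether. By an \emph{ideal}
we mean any non-zero two-sided ideal of $B(H)$, including $B(H)$ itself.
A map between ideals is \emph{Borel} if it is measurable for the
$\sigma$-algebras generated by the matrix entries.

\begin{maintheorem}\label{A}
Let $\I$ and $\J$ be ideals. There are Borel additive maps $T:\J\to\I$ and
$S:\I\to\J$ with $ST=\mathrm{id}$ if and only if $\J=\I$ or $\J=C_2$.
In particular, if there is an additive bijection $\J\to\I$ which is Borel
together with its inverse, then $\J=\I$.
\end{maintheorem}

If an ideal carries a Polish group topology with continuous matrix entries,
then the entries generate its Borel sets \cite[Section 15.A]{Kechris}. Hence
two such ideals which are isomorphic as topological groups coincide. This
covers Fr\'echet ideals such as $\bigcap_{q>1}C_q$.

A \emph{quasi-Banach ideal} is an ideal with a complete quasi-norm satisfying
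$\norm{axb}_\I\le\norm a\norm x_\I\norm b$. Its \emph{Banach envelope} is its
completion in the norm $\sup\{\abs{\phi(x)}:\norm\phi_{\I^*}\le1\}$.
Quasi-Banach ideals which coincide as sets have equivalent quasi-norms, by the
closed graph theorem.

\begin{maintheorem}\label{B}
Let $\I$ be a quasi-Banach ideal which is separable or, more generally, has
separable Banach envelope. A quasi-Banach ideal $\J$ is isomorphic to a
complemented subspace of $\I$ if and only if $\J=\I$ or $\J=C_2$. It is
isomorphic to $\I$ if and only if $\J=\I$.
\end{maintheorem}

This includes the non-separable weak Schatten classes $C_{p,\infty}$, $0<p<1$
(Remark~\ref{rem:weak}).

The proof studies the scalars $S(aT(e_{nj})b)_{nj}$ for $n$ much larger than
$j$. As in \cite{AL,Arazy}, the operator $T(e_{nj})$ is split into a row part,
a column part and a remainder. Two ideas are taken from \cite{GH}: the
Hilbert--Schmidt class is detected by comparing a row or column with a
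diagonal, and the remainder is handled by a trace inequality averaged over
orthonormal pairs (Lemma~\ref{mixed}). The new ingredients are
Lemma~\ref{inclusions} and Proposition~\ref{criterion}, which turn information
about single matrix coefficients into inclusions between ideals, and the four
implications \eqref{four}. Averages are taken only of scalars and in Hilbert
spaces, and triangular truncation plays no role.

\subsection{Non-separable ideals}
It is natural to ask whether Theorem~\ref{B} holds for all quasi-Banach
ideals. It does not, even for Banach ideals. Write $\mu_n(x)$ for the singular
values of $x$. For $0<p<\infty$ and $\sigma\in\{-1,1\}^\N$, put
\[
 f_\sigma(t)=\sum_{l\ge1}\sigma_l\sin(\pi^{-l}t),\qquad
 \LL_{p,\sigma}=\bigl\{x:\mu_n(x)=O\bigl(n^{-1/p}\exp f_\sigma(\log n)\bigr)\bigr\}.
\]
These are quasi-Banach ideals, and Banach ideals when $p>1$.

\begin{maintheorem}\label{C}
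Suppose that $\sigma$ and $\tau$ differ in infinitely many places. Then
$\LL_{p,\sigma}\ne\LL_{p,\tau}$, and these two ideals are isomorphic if and only
if $p>1$.
\end{maintheorem}

Thus the Borel hypothesis in Theorem~\ref{A} cannot be replaced by
boundedness. The isomorphisms come from the decomposition method for
$\ell_\infty$-sums, as in Leung's work on weak $L^p$ spaces \cite{Leung} and the
Lindenstrauss--Haagerup isomorphism
$B(H)\simeq(\bigoplus_nM_n)_{\ell_\infty}$; see \cite{CS}. The case $p\le1$
follows from Theorem~\ref{principal}, which also gives uniqueness for
$C_{1,\infty}$ among ideals with the Fatou property. We do not decide whether
$C_{p,\infty}$, $p>1$, admits a non-Borel isomorphism onto another ideal.

Section~\ref{sec:prelim} contains the preliminaries, and Section~\ref{sec:HS}
gives conditions which force $\J=C_2$. Theorems~\ref{A} and~\ref{B} are proved
in Section~\ref{sec:unique}, and Theorem~\ref{C} in Section~\ref{sec:nonsep}.

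\section{Preliminaries}\label{sec:prelim}

Scalars are complex; the real versions of Theorems~\ref{A} and~\ref{B} follow by
complexification. Vectors are columns, so $\xi\eta^*$ has rank at most one and
$e_{ij}=e_ie_j^*$. The projection onto the first $N$ coordinates is $p_N$, and
$p_N^\perp=1-p_N$. The operator norm is $\norm\cdot$, and weak convergence of
operators refers to the weak operator topology. We fix a free ultrafilter
$\mathcal U$ on $\N$ and write $\Lim$ for limits along it.

For any bounded $x$, let $\mu_n(x)$ be its distance from the operators of rank
less than $n$. We use the following facts from \cite{Calkin}. Every ideal $\I$
contains the ideal $\F$ of finite-rank operators, and consists of compact
operators unless $\I=B(H)$. If $x\in\I$ and $\mu_n(y)=O(\mu_n(x))$, then
$y\in\I$. So $\I$ is stable under transposition and entrywise conjugation, and
an inclusion $\J\subset\I$ need only be checked on operators $\diag(\alpha)$
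with $\alpha$ non-increasing and strictly positive.

If $\Omega$ is multilinear in $k$ variables, then a finite sum satisfies
\begin{equation}\label{average}
 \sum_i\theta_i\,\Omega(v^1_i,\dots,v^k_i)
 =\E\,\Omega\Bigl(\sum_i\pm v_i^1,\dots,\sum_i\pm v_i^{k-1},
 \sum_i\pm\theta_iv_i^k\Bigr),
\end{equation}
where the signs in the first $k-1$ places are independent and the $i$th sign in
the last place is the product of the other $i$th signs.

A linear functional $\phi$ on an ideal is \emph{normal} if, for every $x$ in
the ideal, $a\mapsto\phi(ax)$ and $a\mapsto\phi(xa)$ are ultraweakly continuous
on $B(H)$. A linear map $T$ between ideals is \emph{normal} if all the
functionals $x\mapsto\xi^*T(x)\eta$ are normal. The category argument in the
next proof goes back to Christensen \cite{Chr}.

\begin{lemma}\label{auto}
\begin{enumerate}
\item[(a)] Every Borel linear map between ideals is normal.
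\item[(b)] Let $\phi$ be a bounded functional on a quasi-Banach ideal $\I$. Then
$\phi_0(x)=\lim_N\phi(p_Nx)$ defines a bounded Borel functional which agrees
with $\phi$ on $\F$. If $\I$ has separable Banach envelope, then $\phi=\phi_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\phi$ be a Borel linear functional, and let $\psi(a)$ be $\phi(ax)$ or
$\phi(xa)$. Being a Borel linear functional on a Banach space, $\psi$ is
bounded. Given mutually orthogonal projections $q_i$, put
\[
 \nu(A)=\psi\Bigl(\sum_{i\in A}q_i\Bigr)-\sum_{i\in A}\psi(q_i)\qquad(A\subset\N).
\]
The series converges absolutely. The function $\nu$ is Borel on $2^\N$,
finitely additive, and zero on finite sets. By the topological zero-one law
\cite[Theorem 8.47]{Kechris}, it equals a constant $c$ on a comeager set. For a
generic partition $\N=A_1\sqcup A_2\sqcup A_3$, that set contains $A_1,A_2,A_3$
and $A_1\cup A_2$. Hence $c=2c$ and $\nu(\N)=3c=0$. A bounded functional which
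is completely additive on projections is ultraweakly continuous
\cite[Corollary III.3.11]{Tak}.

(b) The limit exists because
$\sum_i\abs{\phi(e_{ii}x)}\le\norm\phi\norm x_\I$. It is Borel because
$\phi(e_{ii}x)$ is a bounded functional of the $i$th row of $x$. For $x\in\F$ we
have $p_Nx\to x$ in $\I$, so $\phi_1=\phi-\phi_0$ vanishes on $\F$. Suppose that
$\phi_1(x)=1$. Take an uncountable family of infinite sets $A\subset\N$ with
pairwise finite intersections, and isometries $v_A$ of $H$ onto $\ell_2(A)$.
Then $\phi_1(v_B^*v_Ax)=\delta_{AB}$, and the functionals $\phi_1(v_B^*\,\cdot)$
are uniformly bounded. So the elements $v_Ax$ are uniformly separated in the
envelope.
\end{proof}

\begin{lemma}\label{bounded}
Let $T:\J\to\I$ and $S:\I\to\J$ be normal. For every $x\in\J$ there is $K_x$
such that, for all contractions $a,b,c,c'$,
\[
 \norm{T(cxc')}\le K_x,\qquad \norm{S(aT(cxc')b)}\le K_x .
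\]
Moreover, there is a bounded sesquilinear map $D:H\times H\to B(H)$ with
\begin{equation}\label{D}
 \xi^*S(z)\eta=\Tr\bigl(D(\xi,\eta)^*z\bigr)\qquad(z\in\F).
\end{equation}
\end{lemma}

\begin{proof}
Separately continuous multilinear forms on Banach spaces are bounded. This
gives the first estimate, for any normal map. The form $\xi^*S(aT(cxc')b)\eta$
is continuous in each of $\xi,\eta,a,b$. By normality of $S$ it equals
\[
 \lim_M\lim_N\xi^*S(p_MaT(cxc')bp_N)\eta .
\]
Each term here is a fixed finite combination of coefficients of $T(cxc')$. By
the Banach--Steinhaus theorem the form is also continuous in $c$ and in $c'$,
which gives the second estimate. The first estimate for $S$ and $e_{11}$ shows
that the form $\xi^*S(fg^*)\eta$ is bounded in its four variables. This gives
$D$.
\end{proof}

We write $K$ for a common bound of $K_{e_{11}}$ and $\norm D$. Thus
$\norm{T(x)}$ and $\norm{S(aT(x)b)}$ are at most $K\norm x$ when $x$ has rank
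one and $a,b$ are contractions.

\begin{lemma}\label{inclusions}
Let $R:\I_1\to\I_2$ be a normal map between ideals. Let $(f_k)$, $(g_k)$ be
weakly null and $(\xi_k)$, $(\eta_k)$ bounded in $H$. Put
$y_k=R(\xi_k\eta_k^*)$, and suppose that $f_k^*y_kg_k\not\to0$.
\begin{enumerate}
\item[(a)] If $(\xi_k)$, $(\eta_k)$ and $(y_k)$ are weakly null, then
$\I_1\subset\I_2$.
\item[(b)] If $(\xi_k)$ or $(\eta_k)$ is constant, then $C_2\subset\I_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\I_2$ consists of compact operators and that $f_k^*y_kg_k$
has a non-zero limit. Call a sequence $(h_k)$ \emph{Bessel} if $e_k\mapsto h_k$
extends to a bounded operator. Every weakly null sequence has a Bessel
subsequence.

In case (a), assume that $(\xi_k)$ and $(\eta_k)$ are Bessel, and let $\alpha$
be strictly positive with $\diag(\alpha)\in\I_1$. In case (b), say
$\eta_k=\eta$, pass to a subsequence along which $\xi_k\to\xi$ weakly. Since
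$R(\xi\eta^*)$ is compact, we may subtract $\xi$ from $\xi_k$. So we may assume
that $(\xi_k)$ is Bessel, and then $(y_k)$ is weakly null. In this case let
$\alpha\in\ell_2$ be strictly positive.

In both cases, for every $k_1<k_2<\cdots$, the operator
$x=\sum_r\alpha_r\xi_{k_r}\eta_{k_r}^*$ belongs to $\I_1$, and normality gives
\[
 y:=R(x)=\sum_r\alpha_ry_{k_r}\quad\text{weakly}.
\]
It suffices to choose $(k_r)$ so that $\diag(\alpha)$ lies in the ideal
generated by $y$.

Passing to a subsequence, assume that $y_kg_k\to u$ and $y_k^*f_k\to v$ weakly.
Remove from $f_k$ its component along $u$, and from $g_k$ its component along
$v$. These components tend to zero in norm. After rescaling $f_k$ by a
convergent sequence, we thus have $f_k\perp u$, $g_k\perp v$ and
$f_k^*y_kg_k=1$ for all large $k$, and we discard the other $k$.

Now $f_s^*y_rg_t\to0$ whenever one or two of the three indices equal
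$k\to\infty$ and the others are fixed. For one index this is weak nullity. For
$s=t=k$ it is compactness of $y_r$. In the remaining two cases the limits are
$v^*g_t=0$ and $f_s^*u=0$. We can therefore choose $(k_r)$ inductively so that
$Ve_s=f_{k_s}$ and $We_t=g_{k_t}$ define bounded operators and
\[
 \sum_{(s,r,t)\text{ non-constant}}
 \alpha_s^{-1}\alpha_r\abs{f_{k_s}^*y_{k_r}g_{k_t}}<1 .
\]
Then $V^*yW=\diag(\alpha)(1+Z)$ with $\norm Z<1$, so $\diag(\alpha)\in\I_2$.
\end{proof}

\section{Factorizations which force the Hilbert--Schmidt class}\label{sec:HS}

In this section $T:\J\to\I$ and $S:\I\to\J$ are normal maps. We do not assume
that $ST=\mathrm{id}$. Let $\B_N$ be the set of contractions $a$ with finitely
many non-zero entries such that $a=p_N^\perp ap_N^\perp$.

A family $(\xi_s\eta_s^*)_{s\le d}$ is a \emph{diagonal} if both $(\xi_s)$ and
$(\eta_s)$ are orthonormal. It is a \emph{line} if one of them is orthonormal
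and the other is a constant unit vector. We say that $(x_s)_{s\le d}$ is
\emph{$(\delta,N)$-linked} to $(\xi_s\eta_s^*)_{s\le d}$ if
$\xi_s,\eta_s\in p_N^\perp H$ and there are operators $a_s,b_s$ such that
\[
 \sum_s\theta_sa_s,\ \sum_s\theta_sb_s\in\B_N\quad(\norm\theta_\infty\le1),
 \qquad\abs{\xi_s^*S(a_sT(x_s)b_s)\eta_s}\ge\delta\quad(s\le d).
\]
Multiplying the $a_s$ by scalars, we can make these coefficients equal to
$\delta$.

\begin{proposition}\label{criterion}
Suppose that there is $\delta>0$ such that, for all $d$ and $N$, some diagonal
of length $d$ is $(\delta,N)$-linked to a line, and some line of length $d$ is
$(\delta,N)$-linked to a diagonal. Then $\J=C_2$.
\end{proposition}

\begin{proof}
\emph{Step 1: $\J\subset C_2$.}
Let $z=\diag(\alpha)\in\J$ with $\alpha\ge0$, and link a diagonal $(x_s)$ to a
line $(y_s)$. For $\beta\in\mathbb R^d$, formula \eqref{average} expresses
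$\delta\sum_{s\le d}\alpha_s\beta_s$ as an average of numbers
$\Tr(y^*S(aT(x)b))$. Here $a,b$ are contractions,
$x=\sum\pm\alpha_sx_s=czc'$ with contractions $c,c'$, and
$y=\sum\pm\beta_sy_s$ has trace norm $\norm\beta_2$. By Lemma~\ref{bounded},
$\delta\norm{(\alpha_s)_{s\le d}}_2\le K_z$ for all $d$.

\emph{Step 2: given $N$ and $\alpha_1\ge\dots\ge\alpha_m>0$, there are
$a,b\in\B_N$ and a rank-one $x$ with}
\begin{equation}\label{test}
 \norm x=\norm\alpha_2,\qquad
 \mu_i\bigl(p_N^\perp S(aT(x)b)p_N^\perp\bigr)\ge\delta\alpha_i/2\quad(i\le m).
\end{equation}
Link a line $(x_s)$ of large length $d$ to a diagonal $(\xi_s\eta_s^*)$. The
numbers
\[
 \omega(r,s,t,k,l)=\xi_s^*S(a_kT(x_r)b_l)\eta_t
\]
are the coefficients of a form of norm at most $K$ on
$(\ell_2^d)^3\times(\ell_\infty^d)^2$. Let $i_1,\dots,i_m$ be independent and
uniform in $\{1,\dots,d\}$, and let $(r,s,t,k,l)\in\{1,\dots,m\}^5$ be
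non-constant. Some value $v$ occurring in this tuple occupies at most one of
the first three places. Fix all the random indices except $i_v$. By
\eqref{average}, applied in the places occupied by $v$, the sum of
$\abs{\omega(i_r,i_s,i_t,i_k,i_l)}$ over the $d$ values of $i_v$ is at most
$K\sqrt d$. Hence
\[
 \E\abs{\omega(i_r,i_s,i_t,i_k,i_l)}\le Kd^{-1/2}.
\]
Taking $d$ large, we find distinct $i_1,\dots,i_m$ for which all these numbers
are as small as we please. Put $x=\sum_r\alpha_rx_{i_r}$, $a=\sum_ka_{i_k}$ and
$b=\sum_lb_{i_l}$. The matrix $(\xi_{i_s}^*S(aT(x)b)\eta_{i_t})_{s,t}$ is then
within $\delta\alpha_m/2$ of $\delta\diag(\alpha)$, which gives \eqref{test}.

\emph{Step 3: $\J\ne\F$.}
Otherwise the bounded four-linear map $S(aT(ce_{11}c')b)$ takes values in $\F$.
By Baire's theorem its rank is at most some $r$ on a non-empty open subset of
$B(H)^4$. Taking differences in each variable, we see that its rank is at most
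$16r$ everywhere. This contradicts Step~2.

\emph{Step 4: two estimates.}
Suppose from now on, for a contradiction, that $C_2\not\subset\J$. By
Lemma~\ref{inclusions}(b), applied to $S$ one row or column at a time, for each
fixed $M$ we have
\begin{equation}\label{F1}
 \lim_N\,\sup\{\norm{p_N^\perp S(z)p_N^\perp}:\norm z\le1,\
 z=p_Mz\text{ or }z=zp_M\}=0 .
\end{equation}
Also, for each fixed $z\in\I$,
\begin{equation}\label{F2}
 \lim_N\,\sup_{a,b\in\B_N}
 \bigl(\norm{S(az)}+\norm{S(zb)}+\norm{S(azb)}\bigr)=0 .
\end{equation}
Indeed, by Step~1 and the closed graph theorem, $(a,b)\mapsto S(azb)$ is
bounded into $C_2$. If the pairs of contractions $(a_k,b_k)$ are supported on
disjoint intervals, then \eqref{average} bounds all finite sums
$\sum\pm S(a_kzb_k)$ in $C_2$. Hence $\sum_k\norm{S(a_kzb_k)}_{C_2}^2<\infty$.
The same holds for $S(a_kz)$ and $S(zb_k)$, and \eqref{F2} follows.

\emph{Step 5: gluing.}
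Let $\alpha\in\ell_2$ be non-increasing and strictly positive. We show that
$\diag(\alpha)\in\J$, which is the desired contradiction. By Step~3 there is a
strictly positive $\beta$ with $z=\diag(\beta)\in\J$. Let $x_r=t_rf_rg_r^*$,
where $t_r\ge0$ and $f_r,g_r$ are unit vectors, and suppose that
$\sum t_r/\beta_r<\infty$. Then $\sum x_r=czc'$ with the Hilbert--Schmidt
operators $c=\sum(t_r/\beta_r)^{1/2}f_re_r^*$ and
$c'=\sum(t_r/\beta_r)^{1/2}e_rg_r^*$. So $\sum x_r\in\J$ and, for contractions
$a,b$,
\begin{equation}\label{tail}
 \Bigl\lVert S\Bigl(aT\Bigl(\sum_rx_r\Bigr)b\Bigr)\Bigr\rVert
 \le K_z\sum_r\norm{x_r}/\beta_r .
\end{equation}
The numbers $\gamma(m)=\norm{(\min(\alpha_i,\alpha_m))_{i\ge1}}_2$ tend to zero.
Choose $1=m_1<m_2<\cdots$ growing so fast that
\begin{equation}\label{fast}
 K_z\sum_{r\ge k+2}\gamma(m_r)/\beta_r\le
 \varepsilon_k:=\delta\alpha_{m_{k+1}}/8\qquad(k\ge1).
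\end{equation}

Let $P$ be the set of even, or of odd, positive integers; the indices
$j,k,l,r$ below lie in $P$. For successive $k$ we choose $N_k$, and then
$x_k,a_k,b_k$ as in Step~2 for $N_k$ and the vector
$(\min(\alpha_i,\alpha_{m_k}))_{i\le m_{k+1}}$. In particular
$\norm{x_k}\le\gamma(m_k)$. Write $y_{jrl}=S(a_jT(x_r)b_l)$. We take $N_k$
beyond the supports of the earlier $a_j,b_l$, and so large that, whatever the
outcome of Step~2,
\begin{equation}\label{small}
 \sum_{r<k=\max(j,l)}\norm{y_{jrl}}\le2^{-k}\varepsilon_k,\qquad
 \sum_{\substack{j,r,l\le k\\(j,r,l)\ne(k,k,k)}}
 \norm{p_{N_k}^\perp y_{jrl}p_{N_k}^\perp}\le\varepsilon_k .
\end{equation}
This is possible. The terms with $r<k=\max(j,l)$ are controlled by \eqref{F2}.
Those with $r=k>\min(j,l)$ are controlled by \eqref{F1}, since
$\norm{T(x_k)}\le K\gamma(m_k)$. Those with $j,r,l<k$ are compressions of fixed
compact operators.

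The strong sums $a=\sum a_k$ and $b=\sum b_k$ are contractions. Put
$y_P=S(aT(\sum x_r)b)\in\J$. By normality, $S(aT(x_r)b)=\sum_j\sum_ly_{jrl}$ as
an iterated weak sum. Use \eqref{tail} and \eqref{fast} for $r>k$, and
\eqref{small} for $r\le k$. This gives
\[
 \norm{p_{N_k}^\perp(y_P-y_{kkk})p_{N_k}^\perp}
 \le\varepsilon_k+\sum_{k'>k}2^{-k'}\varepsilon_{k'}+\varepsilon_k
 \le3\varepsilon_k .
\]
By \eqref{test}, $\mu_i(y_P)\ge\delta\alpha_i/2-3\varepsilon_k\ge\delta\alpha_i/8$
whenever $k\in P$ and $m_k\le i\le m_{k+1}$. Thus
$\delta\alpha/8\le\mu(y_{\mathrm{even}})+\mu(y_{\mathrm{odd}})$, and
$\diag(\alpha)\in\J$.
\end{proof}

The next lemma and its use with Haar measure are due to Guo and Huang
\cite[Section 3]{GH}. We recall the short proof.

\begin{lemma}\label{mixed}
Let $B_1,B_2,D_1,D_2\in M_n$ and $u_{ij}(a,b)=\Tr(D_i^*aB_jb)$. The norms of
these bilinear forms on $M_n\times M_n$ satisfy
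\[
 \norm{u_{11}}\le\tfrac12\bigl(\norm{u_{12}}+\norm{u_{21}}\bigr)
 +\norm{u_{11}-u_{22}} .
\]
\end{lemma}

\begin{proof}
Absorbing unitaries into $a$ and $b$, assume that $B_1=\diag(x_k)$ and
$D_1=\diag(y_k)$ with non-negative non-increasing entries. Then
$\norm{u_{11}}=\sum x_ky_k$ by von Neumann's trace inequality. Let $x_k',y_k'$
be the diagonal entries of $B_2,D_2^*$. Applying \eqref{average} to the pairs
$(e_{kk},e_{kk})$ gives
\[
 \sum\abs{x_k'}y_k\le\norm{u_{12}},\quad
 \sum x_k\abs{y_k'}\le\norm{u_{21}},\quad
 \sum\abs{x_ky_k-x_k'y_k'}\le\norm{u_{11}-u_{22}} .
\]
It remains to sum the inequalities
\[
 x_ky_k-\abs{x_ky_k-x_k'y_k'}\le\min(x_ky_k,\abs{x_k'y_k'})
 \le\tfrac12\bigl(\abs{x_k'}y_k+x_k\abs{y_k'}\bigr).\qedhere
\]
\end{proof}

Put $\lambda_{nj}(a,b)=S(aT(e_{nj})b)_{nj}$. These numbers are bounded by $K$
for contractions $a,b$.

\begin{proposition}\label{block}
If $\Lim_j\Lim_m\Lim_n\lambda_{nj}(p_m^\perp,p_m^\perp)\ne0$, then $\J=C_2$.
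\end{proposition}

\begin{proof}
Rescale $S$ so that the limit is $1$, and fix $d,N$. Choose a set $G$ of $d+1$
integers $j>N$ for which the inner double limit has real part greater than
$1/2$. We can then choose $N<n_1<\dots<n_d$, coordinate projections
$q_1,\dots,q_d$ onto disjoint finite intervals beyond $N$, and projections
$q_s',q_s''\le q_s$, such that
\[
 \operatorname{Re}\lambda_{n_sj}(q_s',q_s'')>1/2\qquad(j\in G,\ s\le d).
\]
At each step one chooses $m$, then $n_s$, and then truncates the two copies of
$p_m^\perp$ in turn, using normality of $S$.

For $u,w\in\ell_2(G)$ consider the bilinear form on $q_sB(H)q_s$ given by
\[
 \beta_s(u,w)(a,b)=e_{n_s}^*S(aT(e_{n_s}u^*)b)w
 =\Tr\bigl(D(e_{n_s},w)^*aT(e_{n_s}u^*)b\bigr),
\]
and let $c_s(u,w)$ be its norm. With $u_\pm=(u\pm w)/\sqrt2$ we have
$\beta_s(u,u)-\beta_s(w,w)=\beta_s(u_+,u_-)+\beta_s(u_-,u_+)$. So
Lemma~\ref{mixed} gives
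\begin{equation}\label{haar}
 c_s(u,u)\le\tfrac12\bigl(c_s(u,w)+c_s(w,u)\bigr)+c_s(u_+,u_-)+c_s(u_-,u_+).
\end{equation}
Let $u_0,\dots,u_d$ be a Haar-distributed orthonormal basis of $\ell_2(G)$, and
take $(u,w)=(u_0,u_s)$. The four pairs on the right of \eqref{haar} have the
same distribution, while
\[
 \E c_s(u_0,u_0)\ge\abs{\E\beta_s(u_0,u_0)(q_s',q_s'')}
 =\frac1{d+1}\Bigl\lvert\sum_{j\in G}\lambda_{n_sj}(q_s',q_s'')\Bigr\rvert>\frac12 .
\]
Hence $\E c_s(u_0,u_s)=\E c_s(u_s,u_0)\ge1/6$.

Since $c_s\le K$ on unit vectors, some basis satisfies $c_s(u_0,u_s)\ge1/7$ for
at least $d/(42K)$ indices $s$. On these indices the line $(e_{n_s}u_0^*)$ is
$(1/7,N)$-linked to the diagonal $(e_{n_s}u_s^*)$. The same argument with
$c_s(u_s,u_0)$ links a diagonal to a line. As $d$ is arbitrary,
Proposition~\ref{criterion} applies.
\end{proof}

\section{Uniqueness of the symmetric structure}\label{sec:unique}

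We keep the normal maps $T,S$ and the notation of Section~\ref{sec:HS}.

\begin{proposition}\label{column}
If $\Lim_j\Lim_m\Lim_n\lambda_{nj}(1,p_m)\ne0$, then $\J=\I$ or $\J=C_2$.
\end{proposition}

\begin{proof}
Put $X_{nj}=T(e_{nj})$ and $D_{nj}=D(e_n,e_j)$. Define operators $X_j,D_j$ from
$H$ into its ultrapower $H_{\mathcal U}$ by $X_jg=(X_{nj}g)_n$ and
$D_jg=(D_{nj}g)_n$. Their ranges span a separable closed subspace $L$. Apply
the Gram--Schmidt process, for each $n$, to representatives of an orthonormal
basis of $L$, making an arbitrary choice at each degenerate step. This gives
isometries $U_n:L\to H$ such that $(U_nf)_n$ represents $f$ for every $f\in L$.

The maps $T(\xi\eta^*)$ and $D(\xi,\eta)$ are bounded and sesquilinear. Hence
$X_{nj},D_{nj}\to0$ weakly as $n\to\infty$, and so $\Lim_nU_nf=0$ weakly for
$f\in L$. For the same reason $\norm{\sum t_jX_j}$ and $\norm{\sum t_jD_j}$ are
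at most $K\norm t_2$, so $X_j,D_j\to0$ weakly. We claim that, for
\emph{strong} convergence as $j\to\infty$,
\begin{equation}\label{four}
\begin{aligned}
 X_j^*\not\to0&\ \Longrightarrow\ \J\subset\I,&\qquad
 X_j\not\to0&\ \Longrightarrow\ \J\subset C_2,\\
 D_j^*\not\to0&\ \Longrightarrow\ \I\subset\J,&
 D_j\not\to0&\ \Longrightarrow\ C_2\subset\J .
\end{aligned}
\end{equation}

Suppose that the weakly null sequence $g_j=X_j^*f$ is not norm null. We have
$\Lim_n(U_nf)^*X_{nj}g_j=\norm{g_j}^2$. Choose $n_j>j$ at which this limit is
attained to within $1/j$, and such that $\norm{p_jU_{n_j}f}$ and
$\norm{p_jX_{n_jj}p_j}$ are less than $1/j$. Lemma~\ref{inclusions}(a), applied
to $T$ and the operators $e_{n_jj}$, gives $\J\subset\I$.

If $g_j=D_j^*f$ is not norm null, then \eqref{D} gives
$\Lim_nS((U_nf)g_j^*)_{nj}=\norm{g_j}^2$, while $\Lim_nS((U_nf)g_j^*)=0$ weakly.
Choosing $n_j$ in the same way and applying Lemma~\ref{inclusions}(a) to $S$,
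we get $\I\subset\J$.

If $X_jg\not\to0$, there are increasing sequences $(n_s)$, $(j_s)$ with
$\norm{X_{n_sj_s}g}\ge\varepsilon>0$. For $z=\diag(\alpha)\in\J$,
Lemma~\ref{bounded} gives
\[
 \varepsilon^2\sum_{s\le d}\abs{\alpha_s}^2
 \le\E\Bigl\lVert T\Bigl(\sum_{s\le d}\pm\alpha_se_{n_sj_s}\Bigr)g\Bigr\rVert^2
 \le K_z^2\norm g^2,
\]
so $\J\subset C_2$. Finally, if $D_jg\not\to0$, then the identity
$S((D_{nj}g)g^*)_{nj}=\norm{D_{nj}g}^2$ and Lemma~\ref{inclusions}(b) give
$C_2\subset\J$. This proves \eqref{four}.

Assume now that $\J\ne\I$ and $\J\ne C_2$. By \eqref{four}, one of $(X_j)$,
$(D_j)$ and one of $(X_j^*)$, $(D_j^*)$ tends to zero strongly. Therefore
\begin{equation}\label{vanish}
 \Tr(D_j^*X_jp_m)\to0,\qquad\norm{D_j^*hX_j}_{C_1}\to0\qquad(j\to\infty)
\end{equation}
for each $m$ and each finite-rank projection $h$ on $L$. On the other hand,
$\Tr(D_j^*X_jp_m)=\Lim_n\lambda_{nj}(1,p_m)$ by \eqref{D}. So there is
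$\delta>0$ such that $\abs{\Lim_m\Tr(D_j^*X_jp_m)}>3\delta$ for infinitely many
$j$.

Fix $d,N$. We choose $N<j_1<\dots<j_d$, coordinate projections $r_s$ onto
disjoint finite intervals beyond $N$, and mutually orthogonal finite-rank
projections $h_s$ on $L$, with
\begin{equation}\label{hump}
 \abs{\Tr(D_{j_s}^*h_sX_{j_s}r_s)}>\delta .
\end{equation}
At step $s$, let $h=\sum_{t<s}h_t$ and let $m\ge N$ lie beyond the earlier
intervals. Choose $j=j_s$ and $m'>m$ such that both quantities in
\eqref{vanish} have modulus less than $\delta$ and
$\abs{\Tr(D_j^*X_jp_{m'})}>3\delta$. Put $r_s=p_{m'}-p_m$, and let $h_s$ be the
range projection of $(1-h)X_jr_s$. Then $h_sX_jr_s=(1-h)X_jr_s$, which gives
\eqref{hump}.

Along $\mathcal U$ we have $U_n^*X_{nj_s}r_s\to X_{j_s}r_s$ and
$U_n^*D_{nj_s}r_s\to D_{j_s}r_s$ in norm. Hence there is $A\in\mathcal U$ such
that, for all $n,n'\in A$ and $s\le d$,
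\begin{equation}\label{move}
 \abs{S(U_{n'}h_sU_n^*T(e_{nj_s})r_s)_{n'j_s}}
 =\bigl\lvert\Tr\bigl((U_{n'}^*D_{n'j_s}r_s)^*h_s\,U_n^*X_{nj_s}r_s\bigr)\bigr\rvert
 >\delta .
\end{equation}
Now let $h=\sum_{s\le d}h_s$. Since $\Lim_n\norm{p_MU_nh}=0$ for every $M$, we
can choose $N<n_0<\dots<n_d$ in $A$, and coordinate projections $q_0,\dots,q_d$
onto disjoint finite intervals beyond $N$, such that $W_s=q_sU_{n_s}h$ is as
close to $U_{n_s}h$ as we please. The operators $a_s=W_sh_sW_0^*$,
$1\le s\le d$, satisfy $\sum\theta_sa_s\in\B_N$ for $\norm\theta_\infty\le1$.
By \eqref{move} and Lemma~\ref{bounded}, the pairs $(a_s,r_s)$ show that the
line $(e_{n_0j_s})_s$ is $(\delta/2,N)$-linked to the diagonal
$(e_{n_sj_s})_s$. The pairs $(a_s^*,r_s)$ give the link in the opposite
direction. Proposition~\ref{criterion} yields $\J=C_2$, a contradiction.
\end{proof}

\begin{theorem}\label{large}
Let $T:\J\to\I$ and $S:\I\to\J$ be normal maps between ideals. If
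$\Lim_j\Lim_n(STe_{nj})_{nj}\ne0$, then $\J=\I$ or $\J=C_2$.
\end{theorem}

\begin{proof}
For every $m$,
\[
 (STe_{nj})_{nj}=\lambda_{nj}(p_m^\perp,p_m^\perp)+\lambda_{nj}(1,p_m)
 +\lambda_{nj}(p_m,1)-\lambda_{nj}(p_m,p_m).
\]
The last term tends to zero as $n\to\infty$, because $p_mT(e_{nj})p_m\to0$. So
one of the first three terms has a non-zero iterated limit. For the first use
Proposition~\ref{block}, and for the second Proposition~\ref{column}. For the
third, apply Proposition~\ref{column} to the normal maps
$x\mapsto T(x)^{\mathsf t}$ and $z\mapsto S(z^{\mathsf t})$, where
$\mathsf t$ denotes the transpose.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
A Borel additive map is real linear, since its entries along each real line
are measurable solutions of Cauchy's equation. Write $T=T_1+T_2$ and
$S=S_1+S_2$, with $T_1,S_1$ linear and $T_2,S_2$ conjugate linear. The linear
part of $ST=\mathrm{id}$ is $S_1T_1+S_2T_2=\mathrm{id}$. Take isometries
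$v_1,v_2$ of $H$ with orthogonal ranges, and put
\[
 T'x=v_1T_1x+v_2\overline{T_2x},\qquad
 S'z=S_1(v_1^*z)+S_2\bigl(\overline{v_2^*z}\bigr),
\]
where the bar denotes entrywise conjugation. These maps are Borel and complex
linear, and $S'T'=\mathrm{id}$. By Lemma~\ref{auto}(a) and Theorem~\ref{large},
$\J=\I$ or $\J=C_2$.

Conversely, an enumeration of the matrix entries identifies $C_2$ with the
first column $\I e_{11}$, onto which $x\mapsto xe_{11}$ projects.

If $T$ is bijective with Borel inverse, the first assertion applies in both
directions. So $\J\ne\I$ would give $\J=C_2=\I$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Let $T:\J\to\I$ and $S:\I\to\J$ be bounded with $ST=\mathrm{id}$. Since $S$ is
onto, $\J$ also has separable envelope. By Lemma~\ref{auto}(b), the entries of
$Tx$ and $Sz$ are Borel functions of $x$ and $z$, and Theorem~\ref{A} applies.
Conversely, the first column is a complemented Hilbertian subspace of $\I$.
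\end{proof}

\begin{remark}\label{rem:weak}
Let $0<p<1$ and $\mu_n(x)\le n^{-1/p}$ for all $n$. Delete the first $N$ terms
of the Schmidt expansion of $x$, and split the others by residues modulo $N$.
Each of the $N$ parts has quasi-norm at most $N^{-1/p}$ in $C_{p,\infty}$, so
their sum has envelope norm at most $N^{1-1/p}$. Hence $\F$ is dense in the
envelope of $C_{p,\infty}$, which is therefore separable.
\end{remark}

\section{On the non-separable case}\label{sec:nonsep}

\subsection{A positive answer without local convexity}
A quasi-Banach ideal has the \emph{Fatou property} if its unit ball is closed
in the weak operator topology. Call a positive non-increasing sequence $w$
\emph{admissible} if
\[
 w(n)\le Cw(2n),\qquad\sum_{l\ge k}w(2^l)\le Cw(2^k)\qquad(n\ge1,\ k\ge0)
\]
for some $C$. Then $\LL_w=\{x:\norm x_w=\sup_n\mu_n(x)/w(n)<\infty\}$ is a
quasi-Banach ideal with the Fatou property. For $w(n)=n^{-1/p}$ it is
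$C_{p,\infty}$. The following lemma is in the spirit of Lyapunov's convexity
theorem.

\begin{lemma}\label{convex}
For every admissible $w$ there is $C_w$ with the following property. Let $\Phi$
be a linear map from $\LL_w$ to a finite-dimensional space, vanishing on $\F$.
If $z$ lies in the convex hull of the unit ball, then $\Phi(z)=\Phi(z')$ for
some $z'$ with $\norm{z'}_w\le C_w$.
\end{lemma}

\begin{proof}
If $v_k$ are contractions with $\rank v_k\le M2^k$, then
$y=\sum_{k\ge0}w(2^k)v_k$ satisfies $\norm y\le Cw(1)$ and
$\mu_{M2^k}(y)\le Cw(2^k)$. So $\norm y_w$ is bounded in terms of $M$ and $w$.
Conversely, the Schmidt expansion writes each element of the unit ball in this
form with $M=1$. Hence, for some $m$,
\[
 z=\sum_kw(2^k)v_k,\qquad\norm{v_k}\le1,\quad\norm{v_k}_{C_1}\le2^k,\quad
 \rank v_k\le2^{m+k}.
\]
Write $v_k=\sum_{h=0}^m2^{-h}v_{kh}$, where $2^{-h}v_{kh}$ collects the Schmidt
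terms with singular values in $(2^{-h-1},2^{-h}]$, or in $(0,2^{-m}]$ if $h=m$.
Then $\sum_h2^{-h}\rank v_{kh}\le3\cdot2^k$.

Let $d$ be the real dimension of the range of $\Phi$, and let $R=2^m(d+1)$.
Divide the Schmidt terms of $v_{kh}$ into $R$ groups, with sums $v_{khr}$ of
rank at most $1+R^{-1}\rank v_{kh}$. Put $z_{hr}=\sum_kw(2^k)v_{khr}\in\LL_w$,
so that $z=\sum_{h,r}2^{-h}z_{hr}$. For each $h$, let $(\theta_{hr})_r$ be a
vertex of the non-empty polytope
\[
 \Bigl\{\theta\in[0,1]^R:\ \sum_r\theta_r=2^{-h}R,\quad
 \sum_r(\theta_r-2^{-h})\Phi(z_{hr})=0\Bigr\}.
\]
At most $d+1$ of its coordinates lie in $(0,1)$, so at most $2^{1-h}R$ are
non-zero. Thus $v_k'=\sum_{h,r}\theta_{hr}v_{khr}$ is a contraction of rank at
most $4R+6\cdot2^k$, and $\Phi(\sum_kw(2^k)v_k')=\Phi(z)$. Omit the finitely
many terms with $2^k<4R$. This leaves the value of $\Phi$ unchanged and gives a
sum $z'$ of the form above with $M=7$.
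\end{proof}

\begin{theorem}\label{principal}
Let $w$ be admissible, and let $\J$ be a non-normable quasi-Banach ideal with
the Fatou property. If $\J$ is isomorphic to a complemented subspace of
$\LL_w$, then $\J=\LL_w$.
\end{theorem}

\begin{proof}
Let $T:\J\to\LL_w$ and $S:\LL_w\to\J$ be bounded with $ST=\mathrm{id}$. By
Lemma~\ref{auto} and the Fatou property, the weak limits $T_0x=\lim_NT(p_Nx)$
and $S_0z=\lim_NS(p_Nz)$ define bounded normal maps, which agree with $T$ and
$S$ on $\F$. Suppose that $\J\ne\LL_w$. Put $Q=S_0T_0$ and
$\nu_{jj'}=\Lim_n(Qe_{nj})_{nj'}$. These are the entries of a bounded operator
on $H$. Since $\J\ne C_2$, Theorem~\ref{large} gives $\Lim_j\nu_{jj}=0$.

Given $m$ and $\varepsilon>0$, we can therefore choose $j_1<\dots<j_m$ with
$\abs{\nu_{j_tj_{t'}}}<\varepsilon$ for all $t,t'$. Also $(Qe_{nj})_{n'j'}\to0$
when one of $n,n'$ tends to infinity and the other is fixed. So there are
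$n_1<\dots<n_m$ such that all the numbers $(Qe_{n_sj_t})_{n_{s'}j_{t'}}$ have
modulus less than $\varepsilon$. Define $V,W:\mathbb C^m\to H$ by
$Ve_s=e_{n_s}$ and $We_t=e_{j_t}$, and let $\Phi(z)=V^*(Sz-S_0z)W$. For
$x\in M_m$,
\[
 \Phi(T(VxW^*))=x-V^*Q(VxW^*)W .
\]
If $\varepsilon$ is small, it follows that
$\norm x_\J\le2\kappa\norm{\Phi(T(VxW^*))}_\J$, where $\kappa$ is the constant
in the quasi-triangle inequality of $\J$. The map $\Phi$ vanishes on $\F$. By
Lemma~\ref{convex}, the convex hull of the unit ball of $(M_m,\norm\cdot_\J)$ is
bounded by $2\kappa C_w\norm{S-S_0}\norm T$, independently of $m$. By the Fatou
property the same bound holds in $\J$. So $\J$ is normable, a contradiction.
\end{proof}

If $\LL_w$ is normable, averaging the cyclic permutations of
$\diag(w(1),\dots,w(n))$ gives $W_n:=\sum_{i\le n}w(i)\le Cnw(n)$. Then
$W_n\ge(1+1/(Cn))W_{n-1}$, and hence
\begin{equation}\label{normable}
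 w(n)\ge c\,n^{c-1}\qquad\text{for some }c>0\text{ and all }n.
\end{equation}
In particular $C_{1,\infty}$ is not normable. By Theorem~\ref{principal}, no
other quasi-Banach ideal with the Fatou property is isomorphic to it.

\subsection{Counterexamples}

\begin{proof}[Proof of Theorem~\ref{C}]
Dropping finitely many terms from $f_\sigma$ does not change $\LL_{p,\sigma}$,
and makes the Lipschitz constant of $f_\sigma$ as small as we please. We drop
the same terms from $f_\sigma$ and $f_\tau$, and put
\[
 w(t)=t^{-1/p}\exp f_\sigma(\log t),\qquad v(t)=t^{-1/p}\exp f_\tau(\log t).
\]
We may then assume, for some $\eta>0$, that $t^\eta w(t)$ decreases and, if
$p>1$, that $t^{1-\eta}w(t)$ increases; likewise for $v$. Both weights are
admissible, $\LL_{p,\sigma}=\LL_w$ and $\LL_{p,\tau}=\LL_v$.

The numbers $\pi^{-l}$ are linearly independent over $\mathbb Q$, and
$\log(k+1)-\log k\to0$. By Kronecker's theorem, for any phases $(\varphi_l)$
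there are integers $k_i\to\infty$ with $\pi^{-l}\log k_i\to\varphi_l$ modulo
$2\pi$ for every $l$. By dominated convergence,
\begin{equation}\label{shift}
 f_\sigma(t+\log k_i)-f_\sigma(\log k_i)\longrightarrow
 \sum_l\sigma_l\bigl(\sin(\pi^{-l}t+\varphi_l)-\sin\varphi_l\bigr),
\end{equation}
and similarly for $f_\tau$.

If $\LL_w=\LL_v$, then the Lipschitz function $f_\sigma-f_\tau$ is bounded on
$\log\N$, hence on $[0,\infty)$. Taking $\varphi_l=-\sigma_l\pi/2$ in
\eqref{shift}, we find that
$\sum_{l:\sigma_l\ne\tau_l}(1-\cos(\pi^{-l}t))$ is bounded for $t\ge0$. This is
impossible, since the sum has infinitely many non-negative terms, each of mean
value $1$. So $\LL_w\ne\LL_v$.

Let $p\le1$. Since $v(n)=n^{-1/p+o(1)}$, the ideal $\LL_v$ is not normable, by
\eqref{normable}. Theorem~\ref{principal} shows that it is not isomorphic to
$\LL_w$.

Let $p>1$. Then $\sum_{i\le n}w(i)\le Cnw(n)$, so $\norm\cdot_w$ is equivalent to
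the unitarily invariant norm $\sup_n(nw(n))^{-1}\sum_{i\le n}\mu_i(x)$. The same
holds for $v$. Let $Z=(\bigoplus_nM_n)_{\ell_\infty}$, where $M_n$ carries the
norm of $\LL_v$.

First, $\ell_\infty(\LL_v)$ embeds complementably into $Z$. Partition $\N$ into
infinite sets $A_i$, and send $(x_i)$ to the sequence whose $n$th term is
$p_nx_ip_n$ for $n\in A_i$. Weak limits along a free ultrafilter on each $A_i$
give a bounded left inverse.

Next, $Z$ embeds complementably into $\LL_w$. Apply \eqref{shift} with
$\varphi_l=0$ if $\sigma_l=\tau_l$ and $\varphi_l=\pi$ otherwise. The limit is
$f_\tau(t)$, so we can choose integers $k_n$ with
\[
 k_{n+1}\ge2nk_n,\qquad
 \tfrac12v(j)\le w(jk_n)/w(k_n)\le2v(j)\quad(j\le n).
\]
Define
\[
 \Psi((x_n))=\bigoplus_nw(k_n)\,x_n\otimes1_{k_n}.
\]
Suppose that $\norm{x_n}_v\le1$ for all $n$, and list the singular values block
by block. Since $\sum_{i<n}ik_i\le k_n$, the $k_n$ copies of $w(k_n)\mu_j(x_n)$
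occupy positions at most $2jk_n$. Their value is at most
$2w(jk_n)\le4w(2jk_n)$. Hence $\norm{\Psi((x_n))}_w\le4$.

For $y\in\LL_w$, average the $n$th diagonal block of $y$ over conjugations by
$1_n\otimes u$, with $u$ unitary in $M_{k_n}$. The result has the form
$y_n\otimes1_{k_n}$. Since $\LL_w$ is normable,
\[
 \mu_j(y_n)=\mu_{jk_n}(y_n\otimes1_{k_n})\le C\norm y_w\,w(jk_n)
 \le2C\norm y_w\,w(k_n)v(j)\qquad(j\le n).
\]
So $y\mapsto(y_n/w(k_n))_n$ is a bounded left inverse of $\Psi$.

Thus $\LL_w\simeq Y\oplus\ell_\infty(\LL_v)$ for some Banach space $Y$, whence
$\LL_w\simeq\LL_w\oplus\LL_v$. By symmetry $\LL_v\simeq\LL_v\oplus\LL_w$, and so
$\LL_w\simeq\LL_v$.
\end{proof}

\end{document}
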